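# A Brock theorem with universal constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brock gave a combinatorial model for the Weil–Petersson metric, with constants that depend on the surface. We give a model whose multiplicative constant is the same for all surfaces. Triangulations are joined by local moves, independent moves may run in parallel, and a move that lasts for time $\tau$ costs $1/\tau$. The square root of the least total cost is comparable to the Weil–Petersson distance, up to an additive error of order $\sqrt{|\chi|}$.

## 1. Introduction

Let $\Sigma$ be an oriented surface of genus $g$ with $n$ punctures, and put $N=2g-2+n>0$. The Weil–Petersson (WP) metric on $\mathrm{Teich}(\Sigma)$ measures a deformation by the $L^2$ norm of its Beltrami differential. Much of what is known about the resulting distance comes from Brock's theorem [Br], which says that $\mathrm{Teich}(\Sigma)$ and its completion $\overline{\mathrm{Teich}}(\Sigma)$ are quasi-isometric to the pants graph. The constants depend on $g$ and $n$, as they do in the effective estimates of Aougab, Taylor and Webb [ATW]. The theorem therefore says little when the topology grows.

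To study that regime, Cavendish and Parlier [CP] gave weight $\sqrt k$ to $k$ simultaneous pants moves, and bounded the diameter of moduli space by $C\sqrt g\log g$. Wu [Wu] proved the matching lower bound by Riemannian methods. Abadie [Ab1] used zero-shear surfaces to map the hexagon graph of Gültepe and Parlier quasi-isometrically to $\overline{\mathrm{Teich}}(\Sigma)$. With her version of Wolpert's pinching estimate for ideal triangulations [Ab2], she showed that the image is $O(\sqrt{N\log N})$-dense. The uniform combinatorial estimates in these works bound WP distances from above. We prove a two-sided comparison whose multiplicative constant does not depend on the surface. We know of no earlier one.

Our triangulations may have a pinched multicurve, and may have *free* vertices besides the punctures and nodes. Gluing equilateral triangles according to $T$ gives a point $X_T\in\overline{\mathrm{Teich}}(\Sigma)$. There are three kinds of moves:

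- flipping an edge;
- inserting or removing a trivalent free vertex;
- pinching or opening an annulus made of two triangles.

A move *depends* on an earlier one if it removes a triangle that the earlier one created, or if both pinch or open the same curve. A *schedule* gives each move of a sequence a time interval in $[0,1]$, later than the intervals of the moves on which it depends. We set
$$
D(T,T')^2=\inf\ \sum_{\text{moves}}\frac1{\text{duration}},
$$
where the infimum is over all schedules leading from $T$ to $T'$. Thus $k$ independent moves cost $\sqrt k$, and a chain of $k$ dependent moves costs $k$.

Let $|T|$ be the number of triangles. We call $T$ *reduced* if it has no free vertex, or exactly one when there are no punctures or nodes. Then $|T|\le 2N+2$.

**Theorem 3.10.** *There is a universal constant $C$ such that the following hold for all $g$ and $n$.*

1. *Any two triangulations $T,T'$ of $\Sigma$ satisfy*
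$$
\frac1C\,d_{\rm WP}(X_T,X_{T'})\le D(T,T')\le C\Big(d_{\rm WP}(X_T,X_{T'})+\sqrt{|T|+|T'|}\Big).
$$
2. *Every point of $\overline{\mathrm{Teich}}(\Sigma)$ is within $C\sqrt N$ of $X_T$ for some reduced $T$.*

So the reduced triangulations, with the metric $D$, form a model of the WP metric with multiplicative constant $O(1)$ and additive constant $O(\sqrt N)$. The model is equivariant under the mapping class group. It therefore also describes moduli space, whose diameter in large genus is much larger than the additive error.

The additive term in (1) is necessary. Cutting each triangle into four does not change $X_T$, but takes at least $3|T|/2$ moves. For translation lengths $\|\phi\|_{\rm WP}=\inf_X d_{\rm WP}(X,\phi X)$, this term disappears.

**Corollary 3.11.** *For every mapping class $\phi$ and every triangulation $T$,*
$$
\frac1C\|\phi\|_{\rm WP}\le\lim_{k\to\infty}\frac{D(T,\phi^kT)}k\le C\|\phi\|_{\rm WP}.
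$$

We also obtain estimates for two graph metrics. Let $d_1$ be the least number of moves. Following [CP], let $d_\square$ be the least value of $\sum_i\sqrt{k_i}$ over sequences of rounds, where the $i$-th round consists of $k_i$ independent moves.

**Corollary 3.12.** *If $T,T'$ are reduced and $d=d_{\rm WP}(X_T,X_{T'})$, then $d\le Cd_\square(T,T')\le Cd_1(T,T')$, and*
$$
d_\square(T,T')\le C\sqrt{\log(N+1)}\,\big(d+\sqrt N\big),\qquad d_1(T,T')\le C\sqrt N\,\big(d+\sqrt N\big).
$$

The main estimate of [Ab2] also follows, up to the value of its constant (Corollary 3.13). We do not compute $C$. Our schedules pass through triangulations with free vertices, so we make no claim about the path metrics of the pants graph or the hexagon graph themselves.

Simultaneous moves were used for the Teichmüller metric by Rafi and Tao [RT] and for flip graphs by Disarlo and Parlier [DP]. Kahn and Marković [KM] bounded WP distances in terms of the proportion of the surface that is strongly deformed. The closest result in the opposite direction is due to Leininger, Minsky, Souto and Taylor [LMST]. They show that mapping tori with $\sqrt N\|\phi\|_{\rm WP}$ bounded are Dehn fillings of finitely many manifolds.

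### Outline of the proof

For the first inequality in (1), we realize each move by a deformation of the conformal structure on its few triangles. Each deformation has bounded WP speed, and disjoint ones add in $\ell^2$.

For the second, we convert a WP geodesic into a schedule. The velocity of the geodesic is controlled only in $L^2$, so some parts of the surface can change much faster than others. We therefore give each point its own clock, which runs at the local rate of deformation. We cover the thick part by small circles, and replace each circle after a fixed time on its own clock. Inserting or deleting a circle takes a bounded number of moves. Nearby clocks run at comparable rates, which lets us keep interfering replacements apart in time. The cost of the schedule is then bounded by the integral of the squared clock rate, which is at most $C(N+d_{\rm WP}^2)$.

## 2. Set up

The letters $C,c,K$ denote positive universal constants, which may change from line to line.

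### 2.1. Weil–Petersson distance

A Beltrami differential $\mu$ on a hyperbolic surface $X$ satisfies
$$
\|[\mu]\|_{\rm WP}^2\le\int_X|\mu|^2\,dA,\tag{2.1}
$$
with equality if $\mu$ is harmonic. Since $X$ has area $2\pi N$, two surfaces related by a $K$-quasiconformal map that respects the markings satisfy [Li]
$$
d_{\rm WP}(X,Y)\le\tfrac12\sqrt{2\pi N}\,\log K.\tag{2.2}
$$
Any two points of $\mathrm{Teich}(\Sigma)$ are joined by a geodesic [Wo2].

A smooth path in $\mathrm{Teich}(\Sigma)$ lifts to a smooth family $g_t$ of complete hyperbolic metrics on $\Sigma$ whose variation is the harmonic representative $\mu_t$ of the velocity. Along this *horizontal lift* the area form is constant [Ah, Tr], and every nonzero tangent vector $v$ of $\Sigma$ satisfies
$$
\big|\partial_t\log|v|_{g_t}\big|\le|\mu_t|.\tag{2.3}
$$
The lift exists along the whole path even when there are cusps. Indeed $\mu_t$ is bounded, so by (2.3) no trajectory escapes into a cusp.

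The mean value inequality for holomorphic functions shows that harmonic Beltrami differentials on $\mathbb H^2$ satisfy
$$
|\mu(x)|^2\le C\int_{B(x,1)}|\mu|^2\,dA.\tag{2.4}
$$

### 2.2. The augmented Teichmüller space

The completion $\overline{\mathrm{Teich}}(\Sigma)$ is a CAT(0) space made of marked noded surfaces. The stratum where a given multicurve is pinched carries the product of the WP metrics of the parts [Ma, Wo3]. Hence (2.1) and (2.2) hold in each stratum.

A sequence $Y_k$ converges to $Y$ if and only if each compact subset of the parts of $Y$ embeds in $Y_k$, compatibly with the markings, with dilatation tending to $1$. The embeddings can then be chosen with bi-Lipschitz constants tending to $1$ [Abi].

The following computation is taken from [Ab2, Lemma 3.2], and goes back to [Wo1].

**Lemma 2.1.** *Suppose that $Y$ contains a flat cylinder of circumference $1$ and height $H$. The derivative of $Y$ with respect to $H$ is represented by a Beltrami differential $\nu$, supported in the cylinder, with $\int|\nu|^2dA\le2\pi/H^3$.*

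*Proof.* Stretch the middle half of the cylinder. Then $|\nu|=1/H$ there, and $\nu=0$ elsewhere. By the Schwarz lemma, the hyperbolic metric of $Y$ is at most that of the open cylinder, whose density at height $y$ is $(\pi/H)/\sin(\pi y/H)$. So the middle half has area at most $2\pi/H$. ∎

### 2.3. Triangulations and moves

Let $\Gamma$ be a multicurve, possibly empty. Fill each end of $\Sigma\smallsetminus\Gamma$ with a *marked point*. A *triangulation* $T$ of $\Sigma$ consists of $\Gamma$ and a decomposition of this closed surface into triangles, such that every marked point is a vertex. Loops, multiple edges and self-folded triangles are allowed. The unmarked vertices are *free*. Triangulations are considered up to isotopy. If there are $f$ free vertices, then $|T|=2N+2f$.

Make every triangle Euclidean and equilateral with unit sides, and remove the marked points. The resulting conformal structure is $X_T\in\overline{\mathrm{Teich}}(\Sigma)$. If the free vertices are removed too, Schwarz reflection shows that the triangles become ideal hyperbolic triangles glued with zero shears.

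The *moves* are the following operations and their inverses.

- A *flip* changes the diagonal of a quadrilateral formed by two distinct triangles.
- A *stellar move* divides a triangle into three around a new free vertex.
- A *pinch* applies to two triangles that are glued along two edges to form an annulus, provided its core $\gamma$ is essential, non-peripheral and not isotopic to a curve of $\Gamma$. It adds $\gamma$ to $\Gamma$ and replaces the two triangles by two self-folded triangles, whose tips are the new marked points.

The inverse of a pinch is an *opening*. The possible openings of a given pair of self-folded triangles differ by Dehn twists about $\gamma$. The *support* of a move is the region filled by the triangles it removes.

Consider two triangulations of a compact connected surface with the same boundary edges and the same marked points. They are related by flips and stellar moves. Indeed, stellar moves and an isotopy make the vertex sets equal, and the flip graph on a fixed vertex set is connected [Ha].

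### 2.4. Schedules

In a sequence of moves $m_1,\dots,m_k$, we say that $m_j$ *depends* on $m_i$, for $i<j$, if $m_j$ removes a triangle created by $m_i$, or if both moves pinch or open the same isotopy class. Two consecutive moves without dependence commute, since their supports have disjoint interiors.

A *schedule* is such a sequence together with open intervals $I_j\subset[0,1]$, such that $I_i$ lies entirely before $I_j$ whenever $m_j$ depends on $m_i$. Its *energy* is $E=\sum_j1/|I_j|$. We define $D(T,T')$ as the infimum of $\sqrt E$ over the schedules from $T$ to $T'$. We use four elementary facts.

- A schedule has at most $E$ moves.
- A schedule can be reversed.
- Two schedules can be run in succession, during $(0,s)$ and $(s,1)$. For the best $s$, the square roots of their energies add. Thus $D$ satisfies the triangle inequality.
- Schedules in regions with disjoint interiors can be run at the same time, provided no curve is pinched or opened by two of them. Their energies then add.

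### 2.5. Graphs

Graphs in $\Sigma$ are finite, embedded and piecewise smooth. We write $|G|$ for the number of edges, and $\ell_X(G)$ for the infimum of the length on $X$ of graphs isotopic to $G$. The *faces* of $G$ are the components of $\Sigma\smallsetminus G$.

A connected set is *elementary* if its fundamental group has cyclic, possibly trivial, image in $\pi_1\Sigma$. A graph is *admissible* if all its faces are elementary and none of its components is.

**Lemma 2.2.** *Let $A$ be a graph with elementary faces, and let $A^\circ$ be the union of its non-elementary components. Then $A^\circ$ is admissible. Its faces are discs, once-punctured discs and annuli, and the cores of the annuli form a multicurve.*

*Proof.* The boundary curves of a regular neighborhood of $A$ cut $\Sigma$ into pieces. Each piece corresponds to a component of $A$ or to a face. For each essential non-peripheral isotopy class among these curves, remove the annulus between its outermost representatives, or a thin annulus if there is only one representative. Then remove the maximal discs and once-punctured discs bounded by the remaining curves.

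Each component $W$ of what is left is a single piece. Filling the discs back in turns $W$ into a component of the complement of a multicurve, so $W$ is non-elementary. It is therefore a neighborhood of a component of $A$. All other components of $A$ lie in the removed sets, so they are elementary. Thus the faces of $A^\circ$ are, up to isotopy, the removed sets. ∎

Let $G$ be admissible, and let $\Gamma(G)$ be this multicurve. Cutting the faces along $\Gamma(G)$ gives the *cells* of $G$. Each cell is a polygon with at most one marked point inside. The *wheel* of such a polygon is its triangulation as a cone from an interior vertex, which is the marked point if there is one. The wheels of the cells form a triangulation $\widehat G$. Since $|\widehat G|=2|G|$, we have $|G|\ge N$.

The dual graph $T^*$ of any triangulation $T$ is admissible.

**Lemma 2.3.** *We have $D(T,\widehat{T^*})\le3\sqrt{|T|}$. Moreover, some $X\in\mathrm{Teich}(\Sigma)$ satisfies $d_{\rm WP}(X,X_T)\le1$ and $\ell_X(T^*)\le3|T|$.*

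*Proof.* To obtain $\widehat{T^*}$, make a stellar move in every triangle, and then flip every original edge. These are two rounds, of $|T|$ and $3|T|/2$ independent moves.

When all vertices are removed from $X_T$, each edge of $T^*$ joins the centers of two ideal triangles and has length $\log3$. Filling in the free vertices decreases lengths, by the Schwarz lemma. So $T^*$ has length at most $2|T|$ on $X_T$, and it suffices to take $X$ close enough to $X_T$. ∎

### 2.6. Thin parts

Fix $\epsilon=1/100$. A point is *thick* if its injectivity radius is at least $\epsilon$. By the collar theorem [Bu, Chapter 4], every component of the thick part is non-elementary. Every component $Z$ of the thin part is a cusp neighborhood or a collar around a geodesic of length $\ell<2\epsilon$.

In the annular cover of a closed geodesic of length $\ell$, the shortest essential loop through a point at distance $u$ from the core has length $L$ given by
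$$
\sinh(L/2)=\sinh(\ell/2)\cosh u.\tag{2.5}
$$
This formula and its analogue for cusps show that each component of $\overline Z\cap\{\mathrm{inj}\ge\epsilon/2\}$ has diameter at most $3$. If $Z$ is a collar with $\ell\ge\epsilon$, this set is all of $\overline Z$.

## 3. Schedules and the Weil–Petersson distance

### 3.1. From a schedule to a path

**Lemma 3.1.** *Let $f$ be a $K$-quasiconformal homeomorphism from $X_T$ to a hyperbolic surface $Y$, possibly noded. The image of each triangle of $T$ has hyperbolic area bounded in terms of $K$ alone.*

*Proof.* Remove the free vertices and their images. This only increases the hyperbolic metric of $Y$. Now $f$ lifts to a $K$-quasiconformal map $\tilde f$ of $\mathbb H^2$, and the triangle lifts to an ideal triangle.

A $K$-quasiconformal self-map of the unit disc that fixes $0$ satisfies $|f(E)|\le C_K|E|^\alpha$ for Euclidean area, where $\alpha=\alpha(K)>0$ [GR]. By the quasiconformal Schwarz lemma, it also sends each compact set into a compact set that depends only on that set and on $K$. Hence $\mathrm{area}\,\tilde f(E)\le C_K'\,\mathrm{area}(E)^\alpha$ for hyperbolic area, whenever $E$ has bounded hyperbolic diameter.

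An ideal triangle consists of a compact part and three spikes. Each spike is a union of sets isometric to $[0,1]\times[2^j,2^{j+1}]$ in the upper half-plane, for $j\ge0$. These have bounded diameter and area $2^{-j-1}$. Summing over $j$ proves the lemma. ∎

**Proposition 3.2.** *Any two triangulations satisfy $d_{\rm WP}(X_T,X_{T'})\le C\,D(T,T')$.*

*Proof.* We first associate to each kind of move a family of conformal structures on its support, indexed by $s\in[0,1]$. The sides of the support keep their parametrizations, so these structures can be glued to the rest of the surface.

For a flip or a stellar move, fix a piecewise affine homeomorphism from the old support to the new one that is the identity on the sides. If $\mu$ is its Beltrami coefficient, we use the structure $s\mu$.

The support of a pinch is a flat cylinder of circumference $1$ and height $H_0=\sqrt3/2$. For $s<1/2$, stretch it to height $H=H_0(1-2s)^{-2}$. At $s=1/2$ it becomes two half-infinite cylinders. Fix a quasiconformal map from a half-infinite cylinder to a self-folded triangle without its tip, isometric on the boundary loop, and let $\mu$ be its Beltrami coefficient. For $s\ge1/2$, use $(2s-1)\mu$ on both cylinders. For inverse moves, run these families backwards.

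Now take a schedule of energy $E$, and a time $t$. Perform the moves whose intervals have ended. The moves with $t\in I_j$ are pairwise independent, and every move on which they depend has been performed. So they all apply to the current triangulation, their supports share no triangle, and they concern distinct curves. Give the support of each the structure indexed by $s=(t-\inf I_j)/|I_j|$.

This defines a path $Y_t$ from $X_T$ to $X_{T'}$. It is continuous by Section 2.2. Apart from finitely many times, it locally stays in one stratum and is differentiable. Its velocity is represented by
$$
\sum_{j:\,t\in I_j}\nu_j/|I_j|,
$$
where $\nu_j$ is the $s$-derivative of the structure on the support of $m_j$.

We claim that $\int|\nu_j|^2dA\le C$. While a cylinder is being stretched, Lemma 2.1 gives the bound $2\pi H^{-3}(dH/ds)^2=32\pi/H_0$. In all other cases $|\nu_j|\le C$, so it suffices to bound the area of the support.

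A cylinder of height $H\ge H_0$ is the image of a stack of $\lceil H\rceil$ two-triangle annuli under an affine map of bounded dilatation. Hence $Y_t$ is a $K$-quasiconformal image of an equilateral surface, in which each of the remaining supports comes from at most three triangles. Lemma 3.1 now proves the claim.

The supports are disjoint, so (2.1) gives
$$
\|\dot Y_t\|^2_{\rm WP}\le C\sum_{j:\,t\in I_j}|I_j|^{-2}.
$$
The integral of the right side over $[0,1]$ is $CE$. By Cauchy–Schwarz, the path has length at most $\sqrt{CE}$. ∎

### 3.2. Refining a graph

The next proof removes a definite fraction of the vertices of low degree at each step, as in Kirkpatrick's hierarchy for planar triangulations [Ki].

**Lemma 3.3.** *Let $P$ be a polygon with at most one marked point inside. Any triangulation of $P$ with $m$ triangles can be turned into the wheel by a schedule of flips and stellar moves in $P$, of energy at most $Cm$.*

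*Proof.* Let $f(m)$ be the supremum, over such triangulations with at most $m$ triangles, of the infimum of $\sqrt E$. It is finite, because there are finitely many combinatorial types and the wheel is unique up to isotopy. Assume $m\ge32$.

Suppose that $P$ has $k$ sides and $v$ interior vertices. Then $m=k+2v-2$, so there are at least $m/2$ vertices. The triangles have $3m$ corners, so at least $m/4$ vertices have at most $12$ corners each. Discard the marked point, and discard the boundary vertices if $k\le3$. At least $m/8$ vertices remain.

For each remaining vertex $u$, let $W_u$ be the surface obtained by gluing the triangles that contain $u$ along their common edges. If $u$ is interior and there are fewer than three such triangles, add adjacent ones until there are three. We retriangulate $W_u$, keeping its boundary edges and its marked point.

- If $u$ is interior, choose a triangulation without the vertex $u$. It has two fewer triangles. It exists because $W_u$ has at least three triangles, so it is not a monogon or a bigon with $u$ as its only interior vertex.
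- If $u$ is on $\partial P$, choose a triangulation with the same vertices that contains an *ear* at $u$, that is, a triangle having the two sides of $P$ at $u$ as edges.

There are finitely many combinatorial types of $W_u$, so each operation takes a bounded number of moves. Each $W_u$ has at most $12$ triangles, and each triangle lies in boundedly many $W_u$. We can therefore select at least $cm$ of the $W_u$, no two sharing a triangle. Treat them all at once, with energy at most $Cm$.

Cutting off the new ears leaves a polygon $P'$ with at most $(1-c)m$ triangles. Turn $P'$ into a wheel, and then flip the bases of the ears simultaneously. The result is the wheel of $P$. Thus
$$
f(m)\le f\big(\lfloor(1-c)m\rfloor\big)+C\sqrt m,
$$
and summing a geometric series gives $f(m)\le C\sqrt m$. ∎

**Lemma 3.4.** *Let $G\subset G'$ be admissible graphs such that every vertex of $G$ is a vertex of $G'$.*

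1. *Suppose that every edge of $G$ is an edge of $G'$. Call a cell of $G$ modified if it is not a cell of $G'$, and let $m$ be the number of triangles of $\widehat{G'}$ in the modified cells. There is a schedule from $\widehat G$ to $\widehat{G'}$ of energy at most $Cm$. It takes place in the modified cells, and it pinches or opens only curves of $\Gamma(G)\smallsetminus\Gamma(G')$.*
2. *In general, $D(\widehat G,\widehat{G'})\le C\sqrt{|G'|}$.*

*Proof.* (1) We go from $\widehat{G'}$ to $\widehat G$, treating all faces $F$ of $G$ at the same time. If $F$ is a disc or a punctured disc, apply Lemma 3.3. If $F$ is an annulus whose core lies in $\Gamma(G')$, apply Lemma 3.3 to each modified half.

Otherwise $F$ is an annulus triangulated by $\widehat{G'}$. Cut it along a shortest edge path between its boundary circles. This gives a polygon, two of whose sides are copies $e,e'$ of one edge. Using Lemma 3.3 twice, pass to a triangulation of the polygon, without interior vertices, that contains a quadrilateral with opposite sides $e,e'$. In $F$ this quadrilateral is a two-triangle annulus. Pinch it, and apply Lemma 3.3 to the two halves.

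(2) First subdivide the edges of $G$ at the vertices of $G'$. The two triangles of $\widehat G$ along an edge of $G$ form a quadrilateral, and subdividing the edge changes the triangulation only inside it. Apply Lemma 3.3 twice in all these quadrilaterals, and then apply (1). ∎

### 3.3. From a path to a schedule

The following proposition is the main step.

**Proposition 3.5.** *Let $X_0,X_1\in\mathrm{Teich}(\Sigma)$, and let $G_0,G_1$ be admissible graphs. Then*
$$
D(\widehat{G_0},\widehat{G_1})\le C\Big(d_{\rm WP}(X_0,X_1)+\sqrt{|G_0|+|G_1|+\ell_{X_0}(G_0)+\ell_{X_1}(G_1)}\Big).
$$

*Proof.* Put $d=d_{\rm WP}(X_0,X_1)$. Let $g_t$, for $t\in[0,1]$, be a horizontal lift of the geodesic from $X_0$ to $X_1$, so that $\int|\mu_t|^2dA_t=d^2$. A subscript $t$ on a distance, ball, length or injectivity radius refers to $g_t$. Isotope $G_i$ so that its $g_i$-length is at most $\ell_{X_i}(G_i)+1$.

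**Step 1. Local clocks.** Working in the universal cover of $(\Sigma,g_t)$, define
$$
\rho_t(x)^2=1+C_0\int_{\mathbb H^2}e^{-2d(\tilde x,y)}|\mu_t(y)|^2\,dA(y).
$$
By (2.4), we can choose a universal $C_0$ so that $|\mu_t|\le\rho_t$. The triangle inequality gives
$$
\rho_t(y)\le e^{d_t(x,y)}\rho_t(x).\tag{3.1}
$$
Since $e^{-2d(\tilde x,\cdot)}$ is integrable on $\mathbb H^2$, unfolding gives
$$
\int_\Sigma\rho_t^2\,dA_t\le C(N+d^2).\tag{3.2}
$$

Fix $\delta>0$ by $6\delta e^{100}=\log1.01$.

**Claim 3.6.** *Let $I$ be an interval with $\int_I\rho_t(x)\,dt\le6\delta$. For all $s,t\in I$, the metrics $g_s$ and $g_t$ are $1.01$-bi-Lipschitz on $B_s(x,50)$.*

*Proof.* Fix $s$ and let $t$ vary. As long as the metrics are $2$-bi-Lipschitz on this ball, the ball lies in $B_t(x,100)$, where $\rho_t\le e^{100}\rho_t(x)$. By (2.3), the logarithm of the distortion is then at most $6\delta e^{100}$. So the distortion never reaches $2$, and the claim follows by continuity. ∎

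**Step 2. A net in space and time.** Put $r=\epsilon/100$. Let $p=(x_p,t_p)\in\Sigma\times[0,1]$ be such that $x_p$ is thick at time $t_p$. Its *clock*, *lifetime* and *box* are
$$
s_p(t)=\int_{t_p}^t\rho_\tau(x_p)\,d\tau,\qquad L_p=\{t\in[0,1]:|s_p(t)|\le3\delta\},
$$
$$
Q_p=B_{t_p}(x_p,r/400)\times\{t\in[0,1]:|s_p(t)|\le\delta/4\}.
$$
Claim 3.6 applies to $x_p$ on $L_p$. In particular, $\mathrm{inj}_t(x_p)\ge\epsilon/1.01$ for $t\in L_p$.

Give $\Sigma\times[0,1]$ the finite measure $\rho_t\,dA_t\,dt$. Since $\rho\ge1$, the clock $s_p$ advances by at least $\delta/4$ during the time interval of $Q_p$. By (3.1) and Claim 3.6, every box has measure at least $c$. So there is a finite maximal family $\mathcal P$ of points $p$ with disjoint boxes.

Call distinct points $p,q\in\mathcal P$ *neighbors* if $d_t(x_p,x_q)\le20$ for some $t\in L_p\cap L_q$. By Claim 3.6, neighbors satisfy $d_t(x_p,x_q)\le21$ throughout $L_p\cup L_q$. Hence
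$$
e^{-21}\le\rho_t(x_p)/\rho_t(x_q)\le e^{21}\qquad\text{for }t\in L_p\cup L_q.\tag{3.3}
$$

**Claim 3.7.**

1. *If $y$ is thick at time $t$, some $p\in\mathcal P$ satisfies $|s_p(t)|\le\delta$ and $d_t(x_p,y)\le r/100$.*
2. *Each $p\in\mathcal P$ has at most $M$ neighbors, where $M\ge1$ is universal.*
3. *At each time $t$, at most $CN$ lifetimes contain $t$, and $\sum_{p:\,t\in L_p}\rho_t(x_p)^2\le C(N+d^2)$.*

*Proof.* (1) By maximality, the box of $(y,t)$ meets some $Q_p$, say at time $t'$. By Claim 3.6, $d_\tau(x_p,y)\le r/100$ for $\tau$ between $t'$ and $t$. On that interval $\rho_\tau(x_p)\le2\rho_\tau(y)$, so $|s_p(t)|\le\delta/4+2\cdot\delta/4$.

(2) If $q$ is a neighbor of $p$, then (3.3) shows that $Q_q$ lies in
$$
\{(y,t):\ |s_p(t)|\le(3+6e^{21})\delta,\ \ d_t(x_p,y)\le22\}.
$$
By (3.1), this set has measure at most $C$. The boxes are disjoint, and each has measure at least $c$.

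(3) The balls $B_t(x_p,\epsilon/2)$ with $t\in L_p$ are embedded. By (2), no point lies in more than $M+1$ of them. Comparing areas gives the first assertion. The second follows from (3.1) and (3.2). ∎

**Step 3. Circles.** For $p\in\mathcal P$, let $c_p$ be the circle of center $x_p$ and radius $r_p\in[r,1.1r]$ in the metric $g_{t_p}$. It is a fixed curve in $\Sigma$. At any time $t\in L_p$, it encloses $B_t(x_p,0.99r)$ and lies in $B_t(x_p,1.12r)$. In particular, it lies in $\{\mathrm{inj}_t\ge\epsilon/2\}$.

We choose the radii one after another. By the coarea inequality, the mean over $r_p$ of the number of intersections of $c_p$ with a graph is at most $10/r$ times the $g_{t_p}$-length of that graph in $B_{t_p}(x_p,1.1r)$. Apply this to three graphs:

- the union of the circles already chosen for neighbors of $p$, whose length in this ball is bounded by Claims 3.6 and 3.7(2);
- the graph $G_0$, if $0\in L_p$;
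- the graph $G_1$, if $1\in L_p$.

Choose $r_p$ so that each of these counts is at most four times its mean. In the end, each circle meets the circles of its neighbors in a bounded number of points. Since the balls overlap boundedly at each time, we also have
$$
\sum_{p:\,i\in L_p}\#(c_p\cap G_i)\le C\big(\ell_{X_i}(G_i)+1\big),\qquad i=0,1.\tag{3.4}
$$
As the vertices of $c_p$, take one arbitrary point and all intersection points with the circles of neighbors. Each circle then has a bounded number of edges.

**Step 4. The graphs.** A subset $\mathcal S\subset\mathcal P$ is *suitable at time $t$* if
$$
\{p:|s_p(t)|\le\delta\}\subset\mathcal S\subset\{p:t\in L_p\}.
$$
For such a subset, let $A$ be the graph $\bigcup_{p\in\mathcal S}c_p$, and let $H=A^\circ$.

**Claim 3.8.** *The graph $H$ is admissible. Each of its faces lies inside one of the circles or in the thin part of $g_t$. The boundaries of the cells of $H$ and the elementary components of $A$ have $g_t$-diameter at most $3$.*

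*Proof.* For each thick point $y$, Claim 3.7(1) gives a circle $c(y)\subset A$ centered within $r/100$ of $y$. A face of $A$ that contains $y$ lies inside $c(y)$. A face with no thick point lies in a component of the thin part. So all faces of $A$ are elementary, and $H$ is admissible by Lemma 2.2.

We show that $c(y)\subset H$. If $y,z$ are thick and $r/2\le d_t(y,z)\le3r/2$, then the discs bounded by $c(y)$ and $c(z)$ overlap and neither contains the other. So the two circles meet.

Suppose now that $y,y'$ lie in a component $W$ of the thick part and $d_t(y,y')\le r/2$. Choose $z\in W$ at distance $r$ from $y$. Then $c(z)$ joins $c(y)$ to $c(y')$ inside $B_t(y,3r)$. It follows that, in the universal cover, the circles associated with the points of a lift of $W$ lie in one component of the preimage of $A$. This component is invariant under $\pi_1W$, which is not cyclic. Hence $c(y)\subset H$.

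Therefore each face of $H$ lies inside a circle or in a component $Z$ of the thin part. The boundary of a cell and an elementary component of $A$ are both connected subsets of $A$ contained in the closure of a face of $H$. Since $A\subset\{\mathrm{inj}_t\ge\epsilon/2\}$, the diameter bound follows from Section 2.6. ∎

Suppose that $\mathcal S$ and $\mathcal S\cup\{p\}$ are both suitable at time $t$, with graphs $H\subset H'$. The new edges lie on $c_p$ or on elementary components of $A$ that meet $c_p$. So they lie in $B_t(x_p,4)$.

No component of $H'$ lies in a face of $H$. Hence every modified cell has a new edge ending on its boundary, and that boundary lies in $B_t(x_p,7)$. All edges in this ball belong to $c_p$ or to circles of neighbors of $p$, so their number is bounded.

By Lemma 3.4(1), we can pass from $\widehat H$ to $\widehat{H'}$, or back, by a bounded number of moves in the modified cells. We arrange that every triangle in these cells is replaced, by adding stellar moves and their inverses if necessary. We call this sequence of moves a *job of $p$ at time $t$*. It has at most $L$ moves, with $L$ universal, and it has two properties.

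**(a)** The triangles of $\widehat H$ and $\widehat{H'}$ that it removes or creates are cones over edges contained in $B_t(x_p,7)$.

**(b)** If it pinches or opens a curve $\gamma$, then $\epsilon\le\ell_t(\gamma)<2\epsilon$, and the $g_t$-geodesic of $\gamma$ lies in $B_t(x_p,7)$.

To prove (b), note that $\gamma\in\Gamma(H)\smallsetminus\Gamma(H')$. The corresponding face of $H$ lies in a thin collar $Z$, so $\ell_t(\gamma)<2\epsilon$. If $\ell_t(\gamma)<\epsilon$, the geodesic would miss all the circles, and $\gamma$ would belong to $\Gamma(H')$. So $\ell_t(\gamma)\ge\epsilon$. Then $\overline Z$ has diameter at most $3$ and contains a new edge, which gives (b).

**Step 5. The timetable.** Let $p\in\mathcal P$.

- If $s_p(0)\le-3\delta$, we insert $c_p$ during the window $\{-3\delta\le s_p\le-2\delta\}$. Otherwise $0\in L_p$, and $c_p$ is present from the start.
- If $s_p(1)\ge3\delta$, we delete $c_p$ during the window $\{2\delta\le s_p\le3\delta\}$. Otherwise $1\in L_p$, and $c_p$ stays to the end.

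Put $\eta=\delta/(5Me^{21})$. For each window in turn, choose a closed subinterval $J$ such that
$$
\int_J\rho_t(x_p)\,dt=\eta,\tag{3.5}
$$
and such that $J$ is disjoint from the intervals already chosen for neighbors of $p$. This is possible. There are at most $2M$ such intervals, and by (3.3) each lasts at most $e^{21}\eta$ on the clock $s_p$. So they leave a gap in the window that lasts at least $\delta/(5M)>\eta$ on this clock.

Order the insertions and deletions by the left endpoints of their intervals, breaking ties arbitrarily. Just before and just after each of them, the set of circles present is suitable at that left endpoint. So each of them is realized by a job at that time. Together, the jobs form a sequence of moves from $\widehat{H_0}$ to $\widehat{H_1}$, where $H_i$ comes from a set that is suitable at time $i$. Divide each $J$ into equal subintervals, and assign these in order to the moves of its job.

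**Claim 3.9.** *This is a schedule.*

*Proof.* Dependences within one job are respected. Consider a job of $p$ with interval $J$, starting at $t$, and a later job of $q$ with interval $J'$, starting at $t'$. Suppose that a move of the second job depends on a move of the first. We must show that $t'\notin J$.

Assume that $t'\in J$. Then $t'\in L_p\cap L_q$, and $B_t(x_p,7)\subset B_{t'}(x_p,8)$ by Claim 3.6. Also $p\neq q$, because the two windows of $p$ are disjoint.

If the second job removes a triangle created by the first, then no intermediate job has modified its cell. By (a), its base edge lies in both $B_{t'}(x_p,8)$ and $B_{t'}(x_q,7)$. So $d_{t'}(x_p,x_q)\le15$.

If both jobs pinch or open a curve $\gamma$, then by (b) its $g_t$-geodesic lies in $B_{t'}(x_p,8)$ and has $g_{t'}$-length at most $2.02\epsilon$. Since $\ell_{t'}(\gamma)\ge\epsilon$, formula (2.5) places this curve within distance $2$ of the $g_{t'}$-geodesic. The latter lies in $B_{t'}(x_q,7)$. So $d_{t'}(x_p,x_q)\le17$.

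In both cases $p$ and $q$ are neighbors. Then $J\cap J'=\emptyset$ by construction, a contradiction. ∎

**Step 6. The energy.** A job of $p$ with interval $J$ has energy at most $L^2/|J|$. By (3.5) and Cauchy–Schwarz,
$$
\frac1{|J|}\le\frac1{\eta^2}\int_J\rho_t(x_p)^2\,dt.
$$
The intervals belonging to $p$ are disjoint subsets of $L_p$. Claim 3.7(3) therefore gives
$$
D(\widehat{H_0},\widehat{H_1})^2\le\frac{L^2}{\eta^2}\int_0^1\sum_{p:\,t\in L_p}\rho_t(x_p)^2\,dt\le C(N+d^2).\tag{3.6}
$$

It remains to connect $G_i$ to $H_i$. The graph $H_i$ has at most $CN\le C|G_i|$ edges. By (3.4), the union $G_i\cup H_i$ has at most $C(|G_i|+\ell_{X_i}(G_i))$ edges. It is admissible, since its faces lie in faces of $H_i$ and each of its components contains a non-elementary one. Applying Lemma 3.4(2) twice gives
$$
D(\widehat{G_i},\widehat{H_i})\le C\sqrt{|G_i|+\ell_{X_i}(G_i)}.
$$
Together with (3.6), this proves Proposition 3.5. ∎

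### 3.4. Proof of the main theorem

**Theorem 3.10.** *There is a universal constant $C$ such that the following hold for all $g$ and $n$.*

1. *Any two triangulations $T,T'$ of $\Sigma$ satisfy*
$$
\frac1C\,d_{\rm WP}(X_T,X_{T'})\le D(T,T')\le C\Big(d_{\rm WP}(X_T,X_{T'})+\sqrt{|T|+|T'|}\Big).
$$
2. *Every point of $\overline{\mathrm{Teich}}(\Sigma)$ is within $C\sqrt N$ of $X_T$ for some reduced $T$.*

*Proof of (1).* The first inequality is Proposition 3.2. For the second, choose surfaces $X,X'$ near $X_T,X_{T'}$ by Lemma 2.3. Apply Proposition 3.5 to these surfaces and to the graphs $T^*,T'^*$. Then use the first assertion of Lemma 2.3 at both ends. ∎

*Proof of (2).* By density, it suffices to treat $X\in\mathrm{Teich}(\Sigma)$. We first find a triangulation with $O(N)$ triangles, and then reduce it.

*Triangulating the thick part.* Consider the horocycles of length $2\epsilon$, and the equidistant curves of length $2\epsilon$ on both sides of each closed geodesic of length at most $\epsilon$. Place $100$ equally spaced points on each of these curves. With $a=0.019\epsilon$, the points are $a$-separated, and consecutive ones are within $1.1a$. Extend them to a maximal $a$-separated subset of $X$. The Delaunay cells of its preimage in $\mathbb H^2$ are polygons inscribed in circles of radius at most $a$.

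The segment between two consecutive points of one of our curves is a Delaunay edge. Indeed, every point of the disc having this segment as a diameter is within $0.8a$ of an endpoint, so the disc contains no other point of the set. These segments form regular $100$-gons, which cut off the cusps and the short collars.

On the rest of $X$, the injectivity radius is at least $\epsilon/2$. Triangulate the Delaunay cells there by diagonals. The triangles have sides at least $a$ and circumradius at most $a$. Each is therefore uniformly bi-Lipschitz to an equilateral triangle, by a map that is linear on the sides. By area, there are at most $CN$ of them.

*The cylinders.* A collar or cusp neighborhood is conformally a flat cylinder of circumference $1$. In these coordinates, our polygons are graphs of small slope over horizontal circles, and the part between two of them has height greater than $100$. So each piece that was cut off is uniformly quasiconformal to a flat cylinder, with the sides of the polygons mapped linearly to equal arcs. At each boundary circle, replace a part of height $1$ by a fixed equilateral annulus, with $100$ edges on one side and a single edge on the other.

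We find that $X$ is $K$-quasiconformal to a surface $Y$ made of at most $CN$ equilateral triangles and at most $CN$ flat cylinders. The cylinders have circumference $1$ and heights $H_i\in[1,\infty]$, and each of their boundary circles is one edge. By (2.2), $d_{\rm WP}(X,Y)\le C\sqrt N$.

Stretch all the finite cylinders to heights $H_i(1-s)^{-2}$, for $0\le s<1$. By Lemma 2.1, the squared speed is at most $\sum_i8\pi/H_i\le CN$. In the limiting noded surface, replace each half-infinite cylinder by a self-folded triangle. This is again a $K$-quasiconformal change. We obtain a triangulation $T_1$ with $|T_1|\le CN$ and $d_{\rm WP}(X,X_{T_1})\le C\sqrt N$.

*Removing the free vertices.* As long as some edge of $T_1^*$ separates a disc face from a different face, delete it. The graph stays admissible. At the end, either no disc face remains, or a disc is the only face.

Prune the vertices of valence one and erase those of valence two. The result is a trivalent admissible graph, which is the dual of a reduced triangulation $T$. Lemmas 2.3 and 3.4(2) give $D(T_1,T)\le C\sqrt N$, and Proposition 3.2 completes the proof. ∎

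We now deduce the corollaries stated in the introduction.

*Proof of Corollary 3.11.* The limit exists by subadditivity. Since $\overline{\mathrm{Teich}}(\Sigma)$ is CAT(0), we have $\|\phi\|_{\rm WP}=\lim_k d_{\rm WP}(X,\phi^kX)/k$ for every $X$. Apply Theorem 3.10(1) to $T$ and $\phi^kT$, and divide by $k$. ∎

*Proof of Corollary 3.12.* We have $D\le d_\square\le d_1$, which gives the lower bounds.

For the upper bounds, cut the geodesic from $X_T$ to $X_{T'}$ into at most $1+d/\sqrt N$ arcs of length at most $\sqrt N$. Choose a reduced triangulation near each division point, by Theorem 3.10(2). By Theorem 3.10(1), consecutive triangulations are joined by a schedule of energy $E\le CN$. It has at most $CN$ moves, which gives the bound on $d_1$.

Every interval of such a schedule has length at least $1/E$. Shrink each one to a dyadic interval at least a quarter as long. Then only $O(\log(N+1))$ different lengths occur. If $n_j$ moves have duration $2^{-j}$, then $\sum_j2^jn_j\le4E$.

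Put the moves that have the same interval into one round, and order the rounds by left endpoints. This respects all dependences. There are at most $2^j$ rounds of duration $2^{-j}$. By Cauchy–Schwarz, the total cost is at most
$$
\sum_j\sqrt{2^jn_j}\le C\sqrt{N\log(N+1)}.
$$
Summing over the arcs gives the bound on $d_\square$. ∎

Finally, we return to shearing coordinates.

**Corollary 3.13.** *Let $n\ge1$, and let $\mathcal T$ be an ideal triangulation with shearing coordinates $s_e$. All $Y,Z\in\mathrm{Teich}(\Sigma)$ satisfy*
$$
d_{\rm WP}(Y,Z)\le C\sqrt{N+\sum_{e\in\mathcal T}\big(|s_e(Y)|+|s_e(Z)|\big)}.
$$

*Proof.* On $Y$, draw the edge dual to $e$ from the center of one adjacent ideal triangle to its shear point on $e$, then along $e$ to the other shear point, and then to the other center. This shows that
$$
\ell_Y(\mathcal T^*)\le\sum_e\big(\log3+|s_e(Y)|\big).
$$
Choose a reduced $T$ with $d_{\rm WP}(Y,X_T)\le C\sqrt N$. Proposition 3.5 and Lemma 2.3 give $D(\mathcal T,T)\le C\sqrt{N+\sum_e|s_e(Y)|}$. By Proposition 3.2, the same bound holds for $d_{\rm WP}(Y,X_{\mathcal T})$, with a larger constant. Repeat the argument for $Z$ and add. ∎

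By [Ab2, Lemma 2.2], the truncated length of $e$ is at least $|s_e|+2\log4$. So Corollary 3.13 implies [Ab2, Theorem 3.10], with a different universal constant.
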